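# The Undecidability of Quantum Entropy Inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that no algorithm decides whether a linear inequality among the von Neumann entropies of the marginals of a quantum state holds for all states. The inequalities are unconditional, and the number of parties is a fixed constant. Consequently, no computable list of inequalities generates all the others, and the quantum entropy cone is not semialgebraic. The main tool is a quantum substitute for the copy lemma of classical information theory. It emulates repeated copying across a stack of independent layers, with an error that is linear in the entropies of the state and independent of its dimension.

**Keywords: von Neumann entropy, entropy cone, copy lemma, emulation, undecidability**

## I. Introduction

Converse arguments in quantum information theory rest largely on strong subadditivity [1] and its equivalent form, weak monotonicity. Pippenger [2] showed that these generate all linear entropy inequalities for up to three parties, and raised the problem of describing the inequalities for more parties. This paper shows that the general problem has no effective solution.

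Linden and Winter [3] and Cadney, Linden, and Winter [4] found further inequalities that hold when certain conditional mutual informations vanish exactly. Their proofs use the structure of exact quantum Markov chains [5], which is not stable under perturbation in the way that the classical structure is [6]. Additional unconditional inequalities are known for stabilizer states [7], [8].

More is known for Shannon entropy. Zhang and Yeung [9] found an unconditional inequality beyond the basic ones, and Matúš [10] found infinitely many. Abo Khamis, Kolaitis, Ngo, and Suciu [11] formulated the decision problem for unconditional inequalities. Li [12] and Kühne and Yashfe [13] proved that conditional inequalities are undecidable, and Yashfe [14] proved the same for membership in the closed entropy cone. The cone of subspace ranks was recently shown not to be semialgebraic [15].

Classical results of this kind do not transfer to quantum states. A classical counterexample is also a quantum one, but a classical proof of validity need not be a quantum proof. Such proofs typically use the copy lemma [9], [16], which adjoins a second copy of some variables, conditionally independent of the first given the rest. For quantum states that extension need not exist.

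We get around this obstacle with the strategy that Koetter, Effros, and Médard [17] devised for network equivalence. They cannot reproduce a noisy channel exactly over a bit pipe. Instead they stack $N$ layers of the network, make the bad events exponentially unlikely, and substitute an emulator whose statistics exceed the true ones by a factor of at most $2^{N\nu}$. The exponential margin absorbs this factor. We apply the same three steps to the copy operation.

## II. Intuition and Summary of Results

We prove that there is a number $n_0$ such that validity of linear entropy inequalities on $n$ parties is undecidable for every fixed $n\ge n_0$. The proof maps a Diophantine equation to an inequality. If the equation has no solution, the inequality holds for all quantum states. If it has a solution, the inequality fails for a classical state.

Each variable in the construction is held by many parties. A nonnegative linear combination $\Lambda$ of entropies measures how far these parties are from holding the same classical value. The inequalities contain a large multiple of $\Lambda$, so it suffices to copy with error $O(\Lambda)$. Example 1 shows the natural attempt and its flaw.

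**Example 1.** Let $k$ parties share $\sum_x\sqrt{p(x)}\,|x\rangle^{\otimes k}$. Contracting this vector with its complex conjugate over two of the parties gives $\sum_x p(x)|x\rangle^{\otimes(2k-4)}$. The two halves agree on $x$, as copying requires. But the distribution of $x$ is now proportional to $p(x)^2$, and its entropy may be far from that of $p$. If $p$ is flat to within a factor $2^{N\nu}$, however, the entropy changes by at most $N\nu$. ∎

This contraction is closely related to the canonical purification [18]. To use it, we must flatten many marginals at once. Typical projectors on overlapping sets of parties do not commute, which is a well-known difficulty [19]. Section IV uses the spare parties to place the projectors on sets that do not cross, and then merges parties into blocks. The projectors come from the symmetric group, as in the proof of strong subadditivity in [20].

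Section V contracts arbitrarily many flattened states into a chain. Boundary conditions like those of finitely correlated states [21] keep the error at each site independent of the length.

Section VI uses the chain to iterate a linear recurrence. As in [12]–[14], a linear map is represented by a variable that ties together two independent sets of variables. The recurrence is discounted, so the errors from infinitely many steps have a finite sum. The final reduction is from Hilbert's tenth problem, as in the work of Hatami and Norine on graph densities [22].

## III. The Setup

All systems are finite dimensional, and logarithms have base 2. Given a state, $H(A)$ is the entropy of its marginal on a set $A$ of parties. We write $AB$ for $A\cup B$, and define $H(A|B)$ and $I(A;B|C)$ as usual. For disjoint $A,B,C$, strong subadditivity and weak monotonicity [1] state that

$$H(A|BC)\le H(A|B),\qquad H(A|B)+H(A|C)\ge0.\tag{1}$$

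A *polymatroid* is a nondecreasing submodular set function $f$ with $f(\emptyset)=0$. The corresponding quantities $f(A|B)$ and $I_f(A;B|C)$ are nonnegative and obey the chain rules.

**Definition 1.** An inequality $\sum_A c_AH(A)\ge0$ on $n$ parties is *valid* if it holds for all $n$-party states of all dimensions. The *quantum entropy cone* is the closure of the set of vectors $(H(A))_A$ of these states.

**Definition 2.** Let $V$ be a finite set of *variables*. Form a multigraph on $\{1,\dots,5\}$ with an edge $e_{ij}$ for each pair of vertices and an additional edge $e_S$ between 3 and 4 for each $S\subseteq V$.

The *replicated system* for $V$ has a party $(v,e,j)$ for each variable $v$, edge $e$, and endpoint $j$ of $e$. The *bridge* $v[e]$ consists of the two parties with the given $v$ and $e$. The *block* $v[j]$ consists of all parties with the given $v$ and $j$. We write $S[e]$ and $S[j]$ for the unions over $v\in S$, and put $S[i,j]=S[i]\cup S[j]$.

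There are $2|V|(10+2^{|V|})$ parties. Each lies in one bridge and one block. Designate one party $v^*$ of each variable. For a state of the replicated system, define

$$\Lambda=\sum_{v\in V}\ \sum_{p\ne p'}H(p|p'),\qquad g(S)=H(\{v^*:v\in S\})+|S|\Lambda,$$

where the inner sum is over ordered pairs of parties of $v$. Through Section V, all constants depend only on $|V|$.

**Lemma 1.** *For every state, $\Lambda\ge0$ and $g$ is a polymatroid. If a set $A$ of parties omits at least one party of each variable, and $S$ is the set of variables that it meets, then $H(A)=g(S)+O(\Lambda)$.*

*Proof.* Fix $p$. As $p'$ ranges over the other parties of the same variable, the numbers $H(p|p')$ have nonnegative pairwise sums by (1). Any sum of two or more of them is therefore nonnegative. There are at least three of them, so $\Lambda\ge0$ and each $H(p|p')\le\Lambda$.

Let $p\notin B$. By (1), $H(p|B)\ge-\Lambda$ if $B$ omits another party of the same variable, and $H(p|B)\le\Lambda$ if $B$ contains one. The first bound makes $g$ nondecreasing, and $g$ is submodular by (1).

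For each $v\in S$, delete parties of $v$ from $A$ until one remains. If it is not $v^*$, add $v^*$ and then delete the other. By the two bounds, each step changes the entropy by at most $\Lambda$. ∎

For a vector $x$, not necessarily normalized, $x_A$ denotes the partial trace of $|x\rangle\langle x|$ over the complement of $A$. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert–Schmidt norm. Identity factors are omitted. Lemma 10 in Appendix II collects the norm inequalities that we use.

## IV. Stacked States

Fix a state of the replicated system and two disjoint nonempty sets $Z_0,Z_1\subseteq V$. Let $\psi$ be a purification of the state. The *stacked state* is $\psi^{\otimes N}$, in which each party holds its share of all $N$ layers. Fix $\delta>0$, and put

$$\epsilon=\Lambda+I_g(Z_0;Z_1),\qquad \eta=\epsilon+\delta,\qquad d(S)=2^{Ng(S)}.$$

We write $a\lesssim b$ if $a\le2^{cN\eta}b$ for a constant $c$ and all sufficiently large $N$. How large $N$ must be may depend on the state and on $\delta$.

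Lemma 9 in Appendix I provides a typical projector $\Pi_A$ for each set $A$ of parties. When $A$ is a bridge or block of $v$, define the projector

$$G_A=\Pi_A\prod_{p\in A}\Pi_p.$$

Then

$$\operatorname{tr}G_A\lesssim d(v),\qquad \|\operatorname{tr}_{A\setminus p}G_A\|\lesssim1\quad\text{for each }p\in A.\tag{2}$$

The first bound follows from Lemmas 1 and 9(b). The second follows from Lemmas 1 and 9(d), since the partial trace is invariant under permutations of the layers and is supported in the range of $\Pi_p$.

Let $\mathcal F$ consist of the sets $S[e_S]$ for all $S\subseteq V$, together with the sets $S[e_{12}]$ for $S\in\{Z_0,Z_1,Z_0Z_1\}$. Among the single parties, the bridges, and the members of $\mathcal F$, any two are nested or disjoint. Their projectors therefore commute. Define

$$\xi=\prod_{F\in\mathcal F}\Pi_F\prod_{\text{bridges }b}G_b\ \psi^{\otimes N},\qquad \phi=\prod_{\text{blocks }c}G_c\ \xi.$$

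For a union $U$ of blocks, let $\phi^U$ be defined like $\phi$, but with the factors $G_c$ for $c\subseteq U$ left out. All these vectors have norm at most 1 and are invariant under permutations of the layers. By Lemma 9(a), $\|\phi-\psi^{\otimes N}\|\to0$.

Theorem 2 expresses lower and upper bounds on the entropies of $\phi$ as norm bounds. Unlike typicality, these remain useful when probabilities are multiplied by $2^{O(N\eta)}$.

**Theorem 2.**

*(a) Let $A$ be $S[3]$ or $S[4]$ with $S\subseteq V$, or a union of blocks with $S[1]\subseteq A\subseteq S[1,2]$ and $S\in\{Z_0,Z_1,Z_0Z_1\}$. Then*

$$\|\phi_A\|\lesssim1/d(S),$$

*and the same bound holds with any $\phi^U$ in place of $\phi$. Also $\|\phi_{v[j]}\|\lesssim1/d(v)$ for every block.*

*(b) Let $U=S[3,4]$, or let $U=v[i,j]$ with $i\neq j$ and $S=\{v\}$. There is an operator $E$ on $U$ such that*

$$\phi=E\phi^U,\qquad \|E\|_2^2\lesssim d(S).$$

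*In the second case, also $\|\operatorname{tr}_{v[j]}EE^\dagger\|_2^2\lesssim d(v)$.*

*Proof.* (a) Let $F=S[e_S]$ if $A$ is $S[3]$ or $S[4]$, and let $F=S[e_{12}]$ otherwise. Since $\Pi_F\xi=\xi$, Lemmas 1 and 9(d) give $\|\xi_F\|\lesssim1/d(S)$. Every bridge projector fixes $\xi$, so

$$\xi_F\le\|\xi_F\|\bigotimes_{b\subseteq F}G_b.$$

The set $F\setminus A$ contains at most one party from each of these bridges. Tracing it out and applying (2) gives $\|\xi_{F\cap A}\|\lesssim1/d(S)$.

Now add the parties of $A\setminus F$ one at a time. For each of them, the other party of its bridge lies outside $A$. By Lemma 10(c) and (2), each addition multiplies the bound by a factor $\lesssim1$. Thus $\|\xi_A\|\lesssim1/d(S)$.

Each block lies inside or outside $A$, so by Lemma 10(a) the block projectors do not increase this norm. The bound for a single block follows directly from Lemmas 1 and 9(d).

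(b) In the first case let $F=S[e_S]$ and $Q=\Pi_F$. In the second let $F=v[e_{ij}]$ and $Q=G_F$. The projector $Q$ fixes $\xi$ and commutes with the projectors of blocks outside $U$, so it fixes $\phi^U$. Hence $\phi=E\phi^U$ with

$$E=\Big(\bigotimes_{c\subseteq U}G_c\Big)Q.$$

Each block in $U$ meets $F$ in exactly one party. By (2),

$$\|E\|_2^2=\operatorname{tr}\Big[Q\bigotimes_{c\subseteq U}\operatorname{tr}_{c\setminus F}G_c\Big]\lesssim\operatorname{tr}Q\lesssim d(S).$$

In the second case, let $p$ be the party in $F\cap v[j]$, and let $X=\operatorname{tr}_{v[j]\setminus p}G_{v[j]}$. Then

$$0\le\operatorname{tr}_{v[j]}EE^\dagger=G_{v[i]}\operatorname{tr}_p(XG_F)\,G_{v[i]}\le\|X\|\,\|\operatorname{tr}_pG_F\|\,G_{v[i]}.$$

The last claim follows from (2). ∎

## V. Emulating the Copy Operation

For classical variables, one can adjoin a copy of $V$ that shares $Z_1$ with the original, then a copy that shares $Z_0$ with the new one, and so on. Theorem 3 shows that the entropy relations of such a chain can be met, up to $O(\epsilon)$, for every quantum state.

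We write $S^{(\ell)}=S\times\{\ell\}$ for the copy of $S$ at *site* $\ell$, and $Z_\ell$ for $Z_{\ell\bmod2}$.

**Theorem 3.** *For every state of the replicated system and every $L$, there is a polymatroid $f$ on $V\times\{0,\dots,L\}$ with the following properties.*

*(a) $f(S^{(\ell)})=g(S)+O(\epsilon)$ for all $S\subseteq V$ and all $\ell$.*

*(b) $f(v^{(\ell)}|v^{(\ell-1)})$ and $f(v^{(\ell-1)}|v^{(\ell)})$ are $O(\epsilon)$ for all $\ell\ge1$ and $v\in Z_\ell$.*

*(c) $I_f\big(V^{(0)}\cdots V^{(\ell-1)};V^{(\ell)}\,\big|\,Z_\ell^{(\ell)}\big)=O(\epsilon)$ for all $\ell\ge1$.*

*The constants do not depend on the state, its dimension, or $L$.*

*Proof.* Let $R_i=Z_i[1,2]$ and $d_i=d(Z_i)$ for $i=0,1$. We contract copies of $\phi$ and its conjugate alternately over $R_1$ and $R_0$. Blocks 3, 4, and 5 remain at every site.

**Step 1 - Choose the boundary operators.**
Let $\sigma$ be the maximum of $\langle\phi|D_0\otimes D_1|\phi\rangle$ over positive semidefinite operators $D_i$ on $R_i$ with $\|D_i\|_2=1$. Fix a maximizing pair. The equality case of the Cauchy–Schwarz inequality gives

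$$\operatorname{tr}_{R_{1-i}}(D_{1-i}\,\phi_{R_0R_1})=\sigma D_i,\qquad i=0,1,\tag{3}$$

because the left side is positive semidefinite. We claim that

$$\sigma^{-1}\lesssim(d_0d_1)^{1/2},\qquad \|D_i\|\lesssim d_i^{-1/2},\qquad \operatorname{tr}D_i\lesssim d_i^{1/2}.\tag{4}$$

For the first bound, use the candidates $\Pi_{R_i}/\|\Pi_{R_i}\|_2$. We have $\langle\phi|\Pi_{R_0}\Pi_{R_1}|\phi\rangle\to1$ and $\operatorname{tr}\Pi_{R_i}\lesssim d_i$.

For the second, let $x$ be a unit vector on $R_i$, and let $\tau=\langle x|\phi_{R_0R_1}|x\rangle$, an operator on $R_{1-i}$. Theorem 2(a) and $I_g(Z_0;Z_1)\le\epsilon$ give $\|\tau\|\lesssim1/(d_0d_1)$ and $\operatorname{tr}\tau\lesssim1/d_i$. Therefore

$$\sigma\langle x|D_i|x\rangle=\operatorname{tr}(D_{1-i}\tau)\le\|\tau\|_2\le(\|\tau\|\operatorname{tr}\tau)^{1/2}\lesssim(d_0d_1d_i)^{-1/2}.$$

Together with the first bound, this proves the second. For the third, take the trace of (3) to get $\sigma\operatorname{tr}D_i\le\|D_{1-i}\|$.

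**Step 2 - Define the chain.**
Fix product bases. Let $B_y$ be the matrix with entries $B_y(r_0,r_1)=\phi(r_0,y,r_1)$. Here $r_i$ indexes $R_i$, and $y$ indexes all other parties, including the purifying one. Let $\tilde D_\ell$ be $D_0$ for even $\ell$ and the transpose of $D_1$ for odd $\ell$. Then (3) reads

$$\sum_yB_y\tilde D_1B_y^\dagger=\sigma\tilde D_0,\qquad \sum_yB_y^\dagger\tilde D_0B_y=\sigma\tilde D_1.\tag{5}$$

Define a vector by

$$\Omega(r,y_0,\dots,y_L,r')=\sigma^{-(L+1)/2}\Big[\tilde D_0^{1/2}B_{y_0}B_{y_1}^\dagger B_{y_2}\cdots\tilde D_{L+1}^{1/2}\Big](r,r'),$$

where the factor for site $\ell$ is $B_{y_\ell}$ for even $\ell$ and $B_{y_\ell}^\dagger$ for odd $\ell$.

By (5), tracing out an end index and the adjacent site gives the same operator as tracing out the end index of the chain with that site removed. Since $\operatorname{tr}\tilde D_\ell^2=1$, it follows that $\Omega$ is a unit vector. It also follows that the marginal on consecutive sites can be computed from the chain consisting of those sites alone.

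Let $h$ denote entropy in $\Omega$, divided by $N$.

**Step 3 - Bound the entropies at one site.**
Up to complex conjugation, the marginal at any site is that of the unit vector

$$\chi=\sigma^{-1/2}(D_0^{1/2}\otimes D_1^{1/2})\phi.$$

The operator applied to $\phi$ acts only on blocks 1 and 2. By (4), its squared norm is $\|D_0\|\|D_1\|/\sigma\lesssim1$. This is the counterpart of the emulation bound in [17].

For $j\in\{3,4\}$, Theorem 2(a) and Lemma 10(a) now give $\|\chi_{S[j]}\|\lesssim1/d(S)$. Likewise $\|\chi_{v[5]}\|\lesssim1/d(v)$. Entropy is at least minus the logarithm of the largest eigenvalue, so

$$h(S[j])\ge g(S)-O(\eta),\qquad h(v[5])\ge g(v)-O(\eta).\tag{6}$$

If the set $U$ in Theorem 2(b) avoids blocks 1 and 2, then $\chi=Ex$ with $\|x\|^2\lesssim1$. Lemma 10(b) gives

$$h(S[3,4])\le g(S)+O(\eta),\qquad h(v[i,j])\le g(v)+O(\eta)$$

for distinct $i,j\in\{3,4,5\}$. With (6), the second bound yields

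$$h(v[i]\,|\,v[j])\le O(\eta).\tag{7}$$

By (1), deleting $v[4]$ from a set disjoint from $v[5]$ increases $h$ by at most $h(v[4]\,|\,v[5])$. Deleting all these blocks from $S[3,4]$ and using (6), we obtain

$$h(S[3])=g(S)+O(\eta).\tag{8}$$

**Step 4 - Show that adjacent sites agree.**
For a vector $x$ and a subsystem $C$, let

$$[x]_C=\sum_c x(c,\cdot)\otimes\overline{x(c,\cdot)}$$

be the contraction of $x$ with its conjugate over $C$. Its norm is $\|x_C\|_2$.

Let $i=\ell\bmod2$ and $\zeta=D_{1-i}^{1/2}\phi$. By Step 2, the marginal on sites $\ell-1$ and $\ell$ is that of the unit vector $\sigma^{-1}[\zeta]_{R_i}$.

Fix $v\in Z_i$ and $j\in\{3,4\}$. Put $U=v[2,j]$ and $C=R_i\setminus v[2]$. Theorem 2(b) gives $\zeta=E\zeta'$ with $\zeta'=D_{1-i}^{1/2}\phi^U$. Hence

$$[\zeta]_{R_i}=\hat E\,[\zeta']_C,\qquad \hat E(b,b';u,u')=\sum_cE(c,b;u)\,\overline{E(c,b';u')}.$$

Here $c$ indexes $v[2]$, the indices $b,b'$ refer to the two copies of $v[j]$, and $u,u'$ refer to the two copies of $U$. Regarding $E$ as a vector, the norm formula above and Theorem 2(b) give

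$$\|\hat E\|_2^2=\|\operatorname{tr}_{v[j]}EE^\dagger\|_2^2\lesssim d(v).$$

The set $C$ still contains $Z_i[1]$, so Theorem 2(a) applies to it. This is the reason for contracting two blocks of each variable. With (4), we get

$$\big\|[\zeta']_C\big\|^2\le\|\zeta'\|^2\,\|\zeta'_C\|\le\|D_{1-i}\|^2\,\|(\phi^U)_C\|\lesssim\frac1{d_0d_1}\lesssim\sigma^2.$$

By Lemma 10(b), the two copies of $v[j]$ have joint entropy at most $N(g(v)+O(\eta))$. In view of (6),

$$h\big(v[j]^{(\ell)}\,\big|\,v[j]^{(\ell-1)}\big)\le O(\eta),\qquad h\big(v[j]^{(\ell-1)}\,\big|\,v[j]^{(\ell)}\big)\le O(\eta).\tag{9}$$

**Step 5 - Establish conditional independence.**
Let $P$ consist of the left end index and all sites before $\ell$. As a matrix with rows indexed by $P$, the vector $\Omega$ is a product of two matrices, obtained by cutting the chain just before site $\ell$. Assign a factor $\sigma^{-1/2}$ to each site. By (5), both matrices then have squared Hilbert–Schmidt norm $\operatorname{tr}\tilde D_\ell$. Lemma 10(b) and (4) give

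$$h(P)\le g(Z_\ell)+O(\eta).$$

In the rest of this step, blocks refer to site $\ell$. By (1) and (9), $h(Z_\ell[j]\,|\,P)\le O(\eta)$ for $j=3,4$. With (6), this gives

$$I_h(P;Z_\ell[j])\ge g(Z_\ell)-O(\eta).$$

Weak monotonicity gives $I_h(P;V[3])+I_h(P;Z_\ell[4])\le2h(P)$. Therefore

$$I_h\big(P;V[3]\,\big|\,Z_\ell[3]\big)\le2h(P)-I_h(P;Z_\ell[4])-I_h(P;Z_\ell[3])\le O(\eta).\tag{10}$$

**Step 6 - Pass to a polymatroid.**
Fix a sufficiently large $N$. Identify $v^{(\ell)}$ with the block $v[3]$ at site $\ell$, and put $f(A)=h(A)+c\eta|A|$ for $A\subseteq V\times\{0,\dots,L\}$. This function is submodular. By (1) and (7), adding a block $v[3]$ decreases $h$ by at most $h(v[3]\,|\,v[4])\le O(\eta)$. So $f$ is nondecreasing for a suitable constant $c$.

Equations (8)–(10) give (a)–(c) with $\eta$ in place of $\epsilon$. As $\delta\to0$, these polymatroids remain bounded. Any limit point has the required properties. ∎

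## VI. Undecidability

Fix $r\times r$ matrices $M_1,\dots,M_m$ and a vector $\gamma$ of length $r$, all with nonnegative integer entries. For a word $w=a_1\cdots a_\ell$ over $\{1,\dots,m\}$, let $M_w=M_{a_1}\cdots M_{a_\ell}$. We construct inequalities that test whether a linear functional is nonnegative on every $M_w\gamma$. Constants may now depend on these data.

Let $K$ be a positive integer that is at least twice the largest row sum of $\sum_aM_a$. Consider the recurrence

$$K\,\mathbf F(x)=\gamma\,\mu(x)+\sum_{a=1}^mM_a\mathbf F(xa)\tag{11}$$

in unknown functions $\mu$ and $\mathbf F=(F_1,\dots,F_r)$.

We first remove the coefficients. In each component of (11), write every integer multiple as a repeated sum. Replace the function in each summand by a fresh unknown, and add an equation saying that the fresh unknown equals the function it replaces. The result is a finite system in unknowns $F_\alpha$, among them $\mu$ and $F_1,\dots,F_r$. Each equation $q$ has the form

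$$\sum_{(\alpha,a)\in\mathsf L_q}F_\alpha(xa)=\sum_{(\alpha,a)\in\mathsf R_q}F_\alpha(xa).\tag{12}$$

Here $a\in\{0,\dots,m\}$, we read $x0$ as $x$, and no $\alpha$ occurs twice in one equation.

Let $\mathcal Z$ be the set of symbols $X_\alpha$, $U_{\alpha,a}$ for $0\le a\le m$, and $Y_q$. For a list $\mathsf L\in\{\mathsf L_q,\mathsf R_q\}$, let $X_{\mathsf L}$ and $U_{\mathsf L}$ be the sets of symbols $X_\alpha$ and $U_{\alpha,a}$ with $(\alpha,a)\in\mathsf L$. For a polymatroid $G$ on $\mathcal Z$, put

$$\operatorname{dep}_G(q,\mathsf L)=G(Y_q)+\sum_{(\alpha,a)\in\mathsf L}G(X_\alpha)-G(Y_qX_{\mathsf L})\ge0.$$

Let $\mathcal D$ consist of all $X_\alpha$, $Y_q$, and $U_{\alpha,0}$. For $1\le a\le m$, let $\tau_a:\mathcal D\to\mathcal Z$ send $U_{\alpha,0}$ to $U_{\alpha,a}$ and fix the other symbols.

**Definition 3.** The set $V$ consists of two copies $Z_i=\{z^i:z\in\mathcal Z\}$ of $\mathcal Z$, variables $T_a^i$ for $i\in\{0,1\}$ and $1\le a\le m$, and one more variable $W$. For a state of its replicated system, let

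$$\Phi=\big(g(U_{j,0}^0\,|\,W)\big)_{j=1}^r.$$

Let $\Delta$ be $\Lambda$ plus the sum of the following quantities over all values of their indices.

- **(C1)** $I_g(Z_0;Z_1)$, $\ g(W|Z_0)$, and $I_g(T_a^i;Z_i)$.
- **(C2)** $g(U_{\alpha,a}^i|X_\alpha^i)$, $\ g(U_{\mathsf L_q}^i|U_{\mathsf R_q}^iY_q^i)$, and $g(U_{\mathsf R_q}^i|U_{\mathsf L_q}^iY_q^i)$.
- **(C3)** $g(z^{1-i}\,|\,(\tau_az)^i\,T_a^i)$ and $g((\tau_az)^i\,|\,z^{1-i}\,T_a^i)$ for $z\in\mathcal D$.
- **(C4)** $\operatorname{dep}_G(q,\mathsf L_q)$ and $\operatorname{dep}_G(q,\mathsf R_q)$, where $G(S)=g(S^0|W)$.

Both $\Delta$ and the components of $\Phi$ are integer linear combinations of entropies. By Lemma 1, every listed quantity lies between 0 and $\Delta$, and $\epsilon\le\Delta$.

**Lemma 4.** *There is a positive integer $C$ with the following property. For every state and every $L\ge1$, there are numbers $\mu(w)\ge0$ such that*

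$$\Big\|\Phi-\sum_{|w|<L}K^{-|w|-1}\mu(w)M_w\gamma\Big\|_\infty\le C\Delta+2^{-L}g(V).$$

*Proof.* Take $f$ from Theorem 3 with sites $0,\dots,L+1$. By Theorem 3(a), the quantities (C1)–(C4) are $O(\Delta)$ when evaluated with $f$ at any site.

Define sets $W_w$ recursively by $W_\emptyset=\{W^{(0)}\}$ and

$$W_{wa}=W_w\cup\{(T_a^i)^{(\ell)}\},\qquad \ell=|w|,\quad i=\ell\bmod2.$$

With the same $\ell$ and $i$, define a polymatroid on $\mathcal Z$ by

$$G_w(S)=f\big((S^i)^{(\ell)}\,\big|\,W_w\big).$$

We first show that

$$G_{wa}(S)=G_w(\tau_aS)+O(\Delta)\qquad\text{for }S\subseteq\mathcal D,\ |w|\le L.\tag{13}$$

Let $T=(T_a^i)^{(\ell)}$. Then

$$I_f\big(T;Z_i^{(\ell)}W_w\big)=I_f\big(T;Z_i^{(\ell)}\big)+I_f\big(T;W_w\,\big|\,Z_i^{(\ell)}\big)=O(\Delta).\tag{14}$$

The first term is bounded by (C1). The second is bounded by (C1) when $\ell=0$. When $\ell\ge1$, it is bounded by Theorem 3(c), since $W_w$ lies at earlier sites. Now

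$$\begin{aligned}
G_{wa}(S)&=f\big((S^{1-i})^{(\ell)}\,\big|\,W_wT\big)+O(\Delta)\\
&=f\big(((\tau_aS)^i)^{(\ell)}\,\big|\,W_wT\big)+O(\Delta)\\
&=G_w(\tau_aS)+O(\Delta),
\end{aligned}$$

by Theorem 3(b), (C3), and (14), respectively. This proves (13), with a constant independent of $w$.

The map $\tau_a$ fixes every symbol that appears in $\operatorname{dep}$. So (C4), (13), and induction give

$$\operatorname{dep}_{G_w}(q,\mathsf L)=O((|w|+1)\Delta).$$

Order the list $\mathsf L$. The left side is the sum, over the list, of the mutual information between $X_\alpha$ and the set consisting of $Y_q$ and the earlier symbols $X$. By (C2), replacing every $X_\alpha$ by the corresponding $U_{\alpha,a}$ increases this sum by at most $O(\Delta)$. The sum remains nonnegative, so

$$\sum_{(\alpha,a)\in\mathsf L}G_w(U_{\alpha,a})=G_w(U_{\mathsf L}|Y_q)+O((|w|+1)\Delta).$$

Again by (C2), $G_w(U_{\mathsf L_q}|Y_q)=G_w(U_{\mathsf R_q}|Y_q)+O(\Delta)$.

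Set $F_\alpha(w)=G_w(U_{\alpha,0})$. These numbers lie between 0 and $g(V)+O(\Delta)$. By (13) and the last two equations, they satisfy (12) at each word $w$ with $|w|\le L$, up to $O((|w|+1)\Delta)$. They therefore satisfy (11) for $|w|<L$, up to an error vector $\mathbf e(w)$ of the same order. Iterating gives

$$\mathbf F(\emptyset)=\sum_{|w|<L}K^{-|w|-1}M_w\big(\gamma\mu(w)+\mathbf e(w)\big)+K^{-L}\sum_{|w|=L}M_w\mathbf F(w).$$

The matrices $M_w$ are nonnegative, and $\sum_{|w|=\ell}M_w=(\sum_aM_a)^\ell$ has row sums at most $(K/2)^\ell$. The errors thus contribute at most

$$O(\Delta)\sum_{\ell\ge0}(\ell+1)2^{-\ell}=O(\Delta).$$

The final sum contributes at most $2^{-L}g(V)+O(\Delta)$. Since $\mathbf F(\emptyset)=\Phi+O(\Delta)$, the lemma follows. ∎

Lemma 5 shows that each direction $M_u\gamma$ can be approached with $\Delta=0$. Call a state *linear* if it is classical and each party holds a linear function of a common uniformly distributed vector over $\mathbb F_2$.

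**Lemma 5.** *For every word $u$ and every $L\ge|u|$, there are a linear state with $\Delta=0$ and a number $t>0$ such that*

$$\big\|\Phi/t-K^{-|u|-1}M_u\gamma\big\|_\infty\le2^{-L}\|\gamma\|_\infty.$$

*Proof.* Let $\mathcal R$ be the set of words of length at most $L$. For each letter $a$, extend the injection $x\mapsto xa$, defined for $|x|<L$, to a permutation $x\mapsto x\cdot a$ of $\mathcal R$. Put $x\cdot0=x$.

Let $\mu$ be the indicator function of $u$. With $x\cdot a$ in place of $xa$, equation (11) on $\mathcal R$ is the fixed-point equation of a contraction with rational coefficients. Its unique solution

$$\mathbf F(x)=\sum_wK^{-|w|-1}\mu(x\cdot w)M_w\gamma$$

is rational and nonnegative. At $x=\emptyset$, the only contributing word of length at most $L$ is $u$. Longer words contribute at most $2^{-L}\|\gamma\|_\infty$. Multiplying by a positive integer $t$, we obtain a solution $(F_\alpha)$ of (12) on $\mathcal R$ in nonnegative integers.

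For each $\alpha$ and $i$, let $X_\alpha^i$ be an array of bits with rows indexed by $\mathcal R$. For each $x\in\mathcal R$, it has $F_\alpha(x)$ columns carrying the mark $x$. All entries of all arrays are independent and uniform. Define the other variables as follows.

- $U_{\alpha,a}^i$ selects one entry from each column of $X_\alpha^i$, in the row $y$ for which $y\cdot a$ is the mark of the column. It thus selects $F_\alpha(y\cdot a)$ entries in row $y$.
- By (12), the columns of the arrays in $\mathsf L_q$ can be matched with those of the arrays in $\mathsf R_q$ so that the selected rows agree. Fix one such matching for both values of $i$. Let $Y_q^i$ list the modulo-2 sums of matched columns.
- $T_a^i$ lists the bits $X_\alpha^i(y,c)\oplus X_\alpha^{1-i}(y\cdot a,c)$ for all $\alpha$, rows $y$, and columns $c$.
- $W$ lists all entries of the arrays $X_\alpha^0$ outside row $\emptyset$.

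Give the value of each variable to all of its parties. Then $\Lambda=0$, and $g$ is the Shannon entropy function of these variables.

The quantities (C1) vanish because the two families of arrays are independent and uniform and $W$ is a function of the first. The quantities (C2) vanish by the choice of the matchings.

Given $T_a^i$, each entry $X_\alpha^i(y,c)$ determines $X_\alpha^{1-i}(y\cdot a,c)$, and conversely. This correspondence carries $U_{\alpha,a}^i$ to $U_{\alpha,0}^{1-i}$ and $Y_q^i$ to $Y_q^{1-i}$, so the quantities (C3) vanish.

Given $W$, the entries in row $\emptyset$ are still independent and uniform. No array occurs twice in an equation, so $Y_q^0$ and the arrays of either list are conditionally independent. Hence the quantities (C4) vanish.

Finally, $\Phi_j$ is the number of entries of $U_{j,0}^0$ in row $\emptyset$. This is the scaled value $F_j(\emptyset)$. ∎

**Theorem 6.** *For $\lambda\in\mathbb R^r$, consider the unconditional entropy inequality*

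$$\lambda\cdot\Phi+C\|\lambda\|_1\Delta\ge0.\tag{15}$$

*If $\lambda\cdot M_w\gamma\ge0$ for all words $w$, then (15) is valid. Otherwise it fails for a linear state.*

*Proof.* In the first case, Lemma 4 bounds the left side of (15) below by $-2^{-L}\|\lambda\|_1g(V)$ for every $L$. Let $L\to\infty$.

If $\lambda\cdot M_u\gamma<0$, then Lemma 5 with $L$ large gives a linear state with $\Delta=0$ and $\lambda\cdot\Phi<0$. ∎

The parties, $\Phi$, $\Delta$, and $C$ do not depend on $\lambda$. This allows us to fix the number of parties in the main result.

**Corollary 7.** *There is an $n_0$ such that, for every fixed $n\ge n_0$, validity of $n$-party von Neumann entropy inequalities with integer coefficients is undecidable. It is complete for the co-recursively enumerable sets under many-one reductions.*

*Proof.* By the Davis–Putnam–Robinson–Matiyasevich theorem [23], there is an integer polynomial $P(s,x_1,\dots,x_m)$ such that the $s$-th Turing machine halts if and only if $P(s,x)=0$ for some vector $x$ of nonnegative integers.

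Let $\mathbf v(x)$ list all monomials in $x$ of degree at most $2\deg P$. By the binomial theorem, increasing $x_a$ by one multiplies $\mathbf v(x)$ by a fixed nonnegative integer matrix $M_a$. Put $\gamma=\mathbf v(0)$. Then $M_w\gamma=\mathbf v(x)$, where $x_a$ is the number of occurrences of $a$ in $w$. Let $n_0$ be the number of parties obtained from these data.

Given $s$, let $\lambda$ be the coefficient vector of $P(s,x)^2-1$ as a polynomial in $x$. By Theorem 6, (15) is valid exactly when the $s$-th machine does not halt. Its coefficients are integers computable from $s$, since $C$ is one fixed integer. Unused parties do not affect validity.

Conversely, invalid inequalities are recursively enumerable. By continuity, each fails strictly for some density matrix whose entries have rational real and imaginary parts. One can enumerate these matrices and compute their entropies to increasing precision. ∎

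**Corollary 8.** *For all sufficiently large $n$, the following hold.*

*(a) No recursively enumerable family of valid integer inequalities yields all valid integer inequalities by finite nonnegative combinations.*

*(b) The $n$-party quantum entropy cone is not semialgebraic.*

*Proof.* A family as in (a) would make validity recursively enumerable, by linear programming. This contradicts Corollary 7.

For (b), use the construction above with one variable $x$ and $\mathbf v(x)=(1,x,x^2)$. For real $s$, let $\lambda$ be the coefficient vector of $(x-s)^2-\frac14$. If the cone were semialgebraic, then by the Tarski–Seidenberg theorem so would be the set of $s\ge0$ for which (15) is valid. By Theorem 6, that set is $\{\frac12,\frac32,\frac52,\dots\}$, which is not a finite union of points and intervals. ∎

**Remark 1.** The counterexamples in Theorem 6 are linear states, and these are marginals of stabilizer states. The undecidability in Corollary 7 therefore holds for every class of states that contains the linear ones, including the marginals of stabilizer states.

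## VII. Conclusions

For a sufficiently large fixed number of parties, the linear inequalities obeyed by the von Neumann entropy can be neither decided nor effectively listed. The quantum content of the proof is Theorem 3. When each variable is spread over enough parties, a chain of conditionally independent copies can be emulated at a cost linear in the entropies. Stacking makes this possible even though no exact copy need exist.

The number $n_0$ is very large, and we have not tried to reduce it. The argument needs many parties per variable, so it does not determine the cone for four parties or decide whether the Zhang–Yeung inequality holds for all quantum states. It also concerns exact validity, and does not address whether the quantum entropy cone can be approximated to a prescribed accuracy.

## Appendix I: Lemma 9

The symmetric group $S_N$ acts on the $N$ layers of any set $A$ of parties. Let $\Pi_A$ project onto the sum of the isotypic components whose irreducible representations have dimension between $2^{N(H(A)-\delta)}$ and $2^{N(H(A)+\delta)}$.

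**Lemma 9.**

*(a) $\|\Pi_A\psi^{\otimes N}-\psi^{\otimes N}\|\to0$.*

*(b) $\operatorname{tr}\Pi_A\le2^{N(H(A)+2\delta)}$ for all large $N$.*

*(c) $\Pi_A$ commutes with the action of $S_N$ on any superset of $A$. It commutes with $\Pi_B$ whenever $A$ and $B$ are nested or disjoint.*

*(d) If $X\ge0$ acts on $A$, commutes with $S_N$, and satisfies $\Pi_AX=X$, then $\|X\|\le2^{-N(H(A)-\delta)}\operatorname{tr}X$.*

*Proof.* We use the following standard facts about Schur–Weyl duality [24], [25]. Fix the dimension $k$ of one layer. The irreducible representations that occur are indexed by partitions $\nu$ of $N$ into at most $k$ parts. Their number and their multiplicities are bounded by polynomials in $N$. The representation $\nu$ has dimension $2^{NH(\nu/N)+O(\log N)}$. When $\nu$ is measured on $\rho^{\otimes N}$, the vector $\nu/N$ converges in probability to the ordered spectrum of $\rho$. These facts give (a) and (b).

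The projector $\Pi_A$ is the image of a central element of the group algebra. It is therefore invariant under conjugation by permutations of the layers of any $B\supseteq A$. Since $\Pi_B$ is a linear combination of those permutations, the two projectors commute. The disjoint case is immediate, which proves (c).

For (d), each eigenspace of $X$ with nonzero eigenvalue is a subrepresentation of the range of $\Pi_A$. Its dimension is therefore at least $2^{N(H(A)-\delta)}$. ∎

## Appendix II: Lemma 10

Part (c) below is a form of the duality between conditional min- and max-entropies (compare [26]). We give a direct proof.

**Lemma 10.**

*(a) If $E$ acts within $A$ or within its complement, then $\|(Ex)_A\|\le\|E\|^2\|x_A\|$.*

*(b) Let $E$ map some system into $A$. If $z=(E\otimes1)x$ is a unit vector, then its entropy on $A$ is at most $\log(\|E\|_2^2\|x\|^2)$.*

*(c) Let $p,p'$ be distinct parties outside $A$, and let $G$ be a projector on $pp'$ with $Gx=x$. Then $\|x_{Ap}\|\le\|\operatorname{tr}_pG\|\,\|x_A\|$.*

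*Proof.* Regard a vector as a matrix with rows indexed by $A$. Then $\|x_A\|$ is the squared operator norm of that matrix, which gives (a).

For (b), Hölder's inequality shows that the matrix of $z$ has trace norm at most $\|E\|_2\|x\|$. If its singular values are $s_k$, then Jensen's inequality gives

$$\sum_ks_k^2\log s_k^{-2}\le2\log\sum_ks_k.$$

For (c), let $u$ be a unit vector on $Ap$ and $y$ a unit vector on the complement of $Ap$. Define a map $J$ from $p$ into the complement of $A$ by $Jb=G(b\otimes y)$. Then

$$\|J\|_2^2=\operatorname{tr}\big[(\operatorname{tr}_pG)\,y_{p'}\big]\le\|\operatorname{tr}_pG\|.$$

The vector $G(u\otimes y)=(1_A\otimes J)u$, regarded as a matrix with rows indexed by $A$, has trace norm at most $\|J\|_2$. By duality of the trace and operator norms,

$$|\langle u\otimes y|x\rangle|^2=|\langle G(u\otimes y)|x\rangle|^2\le\|\operatorname{tr}_pG\|\,\|x_A\|.$$

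The maximum of the left side over $u$ and $y$ is $\|x_{Ap}\|$. ∎
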